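\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{quest}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\bE}{\mathbb{E}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}

\begin{document}

\title[Unconditional bases in density $\aleph_1$]{Existence of unconditional bases in $L_p$-spaces and symmetric function spaces of density $\aleph_1$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{46B15, 46B26, 46E30, 60G42}

\begin{abstract}
Let $1<p<\infty$, $p\ne2$, and let $\mu$ be a finite measure. Enflo and Rosenthal proved in 1973 that $L_p(\mu)$ has no unconditional basis if its density is at least $\aleph_\omega$, and left open whether nonseparability alone excludes such a basis. We show in ZFC that it does not: every $L_p$-space of density $\aleph_1$ has an unconditional basis. The proof rests on a maximal inequality for certain families of conditional expectations which need not be nested.
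\end{abstract}

\maketitle

\section{Introduction}

Our starting point is a theorem of Enflo and Rosenthal \cite{ER}. If $1<p<\infty$, $p\neq 2$, the measure $\mu$ is finite, and
$$\operatorname{dens}L_p(\mu)\ge\aleph_\omega,$$
then $L_p(\mu)$ is not isomorphic to a subspace of a Banach space with an unconditional basis. Here $\operatorname{dens}X$ is the least cardinality of a dense subset of $X$.

At the other end of the scale, the Haar system is an unconditional basis of $L_p(0,1)$ by the classical theorem of Paley and Marcinkiewicz (see \cite[Section 2.c]{LT2}). The densities in between were left open in \cite{ER}, and with them the following problem:
\begin{center}
\emph{can a nonseparable space $L_p(\mu)$, with $\mu$ finite and $p\ne2$,\\ have an unconditional basis?}
\end{center}
By Maharam's theorem, the first case to decide is $L_p(\{-1,1\}^{\omega_1})$. The study of subspaces of such spaces, also begun in \cite{ER}, was continued by Johnson and Schechtman \cite{JS}. As far as we know, it has remained undecided even whether $L_p(\{-1,1\}^{\omega_1})$ embeds into a space with an unconditional basis. We prove that \emph{there is one orthogonal system on $\{-1,1\}^{\omega_1}$ which is an unconditional basis of $L_p$ for all $1<p<\infty$} (Theorem \ref{main}).

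The proof has some features in common with a non-embedding argument. Arazy and Lindenstrauss \cite[Theorem 6]{AL}, following an idea in \cite{LP}, showed that $L_p(0,1)$, $p>2$, does not embed into the Schatten class $C_p$. Astashkin, Huang and Sukochev \cite{AHS} developed this into a method for symmetric spaces. One passes to triangular matrices and cuts them into strips, each isomorphic to a Hilbert space. The strips are tested on Rademacher functions restricted to small atoms, and the cuts are placed successively so that each strip collects a fixed amount of norm. Our basis is a triangular array of Rademacher functions restricted to atoms, with all the nonseparability confined to countably many Hilbertian strips. The main estimate is again obtained by successive cuts, each strip now collecting a fixed amount of conditional probability.

Section \ref{prel} contains the notation, the known results that we use, and two lemmas on what we call triangular families of finite sets.

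In Section \ref{constr}, we enumerate the countable ordinals in a coherent way and define the basis. This step is elementary. Similar coherent families of finite subsets of $\omega_1$ appear in the work of Ditor \cite{Dit}, Todorcevic \cite{Tod}, and Bays, Ben-Neria, Kaplan and Simon \cite{BBKS}.

The main work is done in Section \ref{maxsec} (see Propositions \ref{cover} and \ref{maximal}). We show that \emph{the conditional expectations associated with a triangular family satisfy a maximal inequality in $L_s$, $s>1$, with a constant depending only on $s$}. For a chain of sets this is Doob's inequality. For the branches of a tree, the setting of Bourgain, Rosenthal and Schechtman \cite{BRS}, it follows by applying Doob's inequality twice. In general we deduce it from a covering lemma, in the manner of C\'ordoba and Fefferman \cite{CF}. That lemma says that the second moment method is sharp for triangular families. Results of this kind are due to Lyons \cite{Ly} for trees and to Fitzsimmons and Salisbury \cite{FS} for Markov processes.

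In Section \ref{appl}, we prove that the basis is unconditional in $L_p$. We then determine all separable symmetric spaces $E$ for which $E(\{-1,1\}^{\omega_1})$ has an unconditional basis.

The last section concerns arbitrary measures. In particular, \emph{the existence of an unconditional basis in $L_p(\{-1,1\}^{\mathfrak c})$, $p\ne2$, is independent of ZFC}. We do not decide the densities $\aleph_n$ with $2\le n<\omega$.

\section{Preliminaries and auxiliary results}\label{prel}

We work with real scalars; the complex case follows by separating real and imaginary parts. An ordinal is identified with the set of smaller ordinals.

\subsection{Unconditional bases and symmetric spaces}\label{symm}
A family $(x_\gamma)$ of nonzero vectors with dense linear span in a Banach space is an {\it unconditional basis} if, for some $C$,
$$\Big\|\sum\varepsilon_\gamma a_\gamma x_\gamma\Big\|\le C\Big\|\sum a_\gamma x_\gamma\Big\|$$
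for all finitely supported scalar families $(a_\gamma)$ and all signs $\varepsilon_\gamma=\pm1$.

Let $E$ be a separable symmetric function space on $(0,1)$, with Boyd indices $p_E\le q_E$. For a probability space $\Omega$, the space $E(\Omega)$ consists of the functions $f$ whose decreasing rearrangement $f^*$ lies in $E$, with the norm $\|f^*\|_E$. We need two facts. If $1<p_0<p_E\le q_E<p_1<\infty$, then $E$ is an interpolation space between $L_{p_0}$ and $L_{p_1}$ \cite[Theorem 2.b.11]{LT2}. If $E$ embeds into a space with a countable unconditional basis, then $1<p_E\le q_E<\infty$ \cite[Section 2.c]{LT2}.

\subsection{Conditional expectations and martingales}
For a set $V$, we equip $\{-1,1\}^V$ with the uniform product measure $\bP$. The coordinates $r_v$, $v\in V$, are the {\it Rademacher functions}, and linear combinations of their finite products are {\it Walsh polynomials}. For $F\subset V$, let $\Sigma_F$ be the $\sigma$-algebra generated by $r_v$, $v\in F$, and let $\bE_F$ be the corresponding conditional expectation. By independence,
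$$\bE_F\bE_G=\bE_{F\cap G}.$$

Besides optional stopping and Doob's weak type $(1,1)$ inequality, we use Burkholder's inequality \cite{Bur}: for every finite martingale difference sequence $(d_n)$ and $1<p<\infty$,
\begin{equation}\label{burk}
\Big\|\sum d_n\Big\|_p\asymp\Big\|\Big(\sum d_n^2\Big)^{1/2}\Big\|_p,
\end{equation}
with constants depending only on $p$.

\subsection{Haar systems and weights}
Let $v_0,v_1,\dots$ be a finite or infinite sequence of distinct elements of $V$, and put $F(n)=\{v_0,\dots,v_{n-1}\}$. The {\it Haar system} of this sequence consists of the constant $1$ and the functions $r_{v_n}\chi_\Delta$, where $\Delta$ is an atom of $\Sigma_{F(n)}$. It has the same joint distribution as the classical Haar system, or an initial part of it. The following weighted estimate is due, in this sharp form, to Wittwer \cite{Wit}. Any bound depending only on $A$ would suffice for us.

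\begin{lemma}\label{weight}
There is an absolute constant $c$ with the following property. Let $w>0$ be $\Sigma_{F(m)}$-measurable, and suppose that $\bE_{F(n)}w\cdot\bE_{F(n)}(w^{-1})\le A$ for $0\le n\le m$. If $T$ multiplies each element of the Haar system by a sign, then
$$\bE\big((Tf)^2w\big)\le (cA)^2\,\bE(f^2w)$$
for every $\Sigma_{F(m)}$-measurable $f$.
\end{lemma}

The constant term of $f$ causes no difficulty here, since $(\bE f)^2\,\bE w\le A\,\bE(f^2w)$ by the Cauchy--Schwarz inequality.

\subsection{Triangular families}
Let $V$ be linearly ordered. For $F\subset V$, we write $F^v=\{x\in F:x\le v\}$. The empty set counts as an initial segment of every set.

\begin{defn}
A family $\cF$ of finite subsets of $V$ is {\it triangular} if, whenever $F,G\in\cF$ and $v\in F\cap G$, one of the sets $F^v$, $G^v$ contains the other.
\end{defn}

Finite families admitting such an order of $V$ are known in combinatorics as totally balanced, or $\beta$-acyclic, hypergraphs. The next lemma is a standard fact about them (cf. \cite{HKS}).

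\begin{lemma}\label{order}
A finite triangular family can be listed as $F_1,\dots,F_N$ so that
\begin{equation}\label{tri}
F_i\cap F_j\ \text{ is an initial segment of }F_i\text{ whenever }i<j.
\end{equation}
\end{lemma}

\begin{proof}
Use the lexicographic order, in which $F$ precedes $G$ if $\min(F\triangle G)\in G$. Let $F$ precede $G$ and let $v\in F\cap G$. If $F^v\not\subset G$, then $G^v\subsetneq F^v$, whence $\min(F\triangle G)\in F$. This is a contradiction.
\end{proof}

We also need a Markov property. A factorization of the same kind underlies the counting algorithm of Brault-Baron, Capelli and Mengel \cite{BCM}.

\begin{lemma}\label{markov}
Let $F_1,\dots,F_i$ satisfy \eqref{tri}, and let $\phi_l>0$ be $\Sigma_{F_l}$-measurable for $l\le i$. Suppose that $G\subset V$ and that $G\cap F_l$ is an initial segment of $F_l$ for every $l\le i$. Then, with $I=G\cap F_i$,
$$\frac{\bE_G(\phi_1\cdots\phi_i)}{\bE_G(\phi_1\cdots\phi_{i-1})}
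=\frac{\bE_I(\phi_1\cdots\phi_i)}{\bE_I(\phi_1\cdots\phi_{i-1})}.$$
\end{lemma}

\begin{proof}
Join distinct $l,l'\in\{1,\dots,i\}$ by an edge if $F_l\cap F_{l'}\not\subset G$. Suppose that $l<l'$ are joined. Both $F_l\cap F_{l'}$ and $F_l\cap G$ are initial segments of $F_l$, so the first strictly contains the second. Therefore,
\begin{equation}\label{edge}
F_l\cap G\subset F_{l'}\cap G\qquad\text{and}\qquad\min(F_l\setminus G)\in F_{l'}.
\end{equation}
By the second relation, any two neighbours of $l$ which are larger than $l$ are joined to each other. Hence a shortest path has no interior local minimum. A shortest path starting at the largest vertex $i$ is therefore decreasing. Let $\cC$ be the connected component of $i$. Applying the first relation in \eqref{edge} along such a path, we get $F_l\cap G\subset I$ for all $l\in\cC$.

Put $Y=\bigcup_{l\in\cC}F_l\setminus G$. Write $\phi_1\cdots\phi_{i-1}=\psi\psi'$, where $\psi$ collects the factors with $l\in\cC$. Then $\psi$ and $\psi\phi_i$ are $\Sigma_{I\cup Y}$-measurable, while $\psi'$ does not depend on the coordinates in $Y$. Thus,
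$$\bE_G(\psi\psi')=\bE_I\psi\cdot\bE_G\psi',\qquad
\bE_G(\psi\psi'\phi_i)=\bE_I(\psi\phi_i)\cdot\bE_G\psi'.$$
It follows that $\bE_G(\psi\psi'\phi_i)=\theta\,\bE_G(\psi\psi')$ with a $\Sigma_I$-measurable function $\theta$. Applying $\bE_I$ to this identity gives the assertion.
\end{proof}

\section{A Haar system indexed by the countable ordinals}\label{constr}

An enumeration of a countable ordinal $\alpha$ is a listing $\beta(\alpha,0),\beta(\alpha,1),\dots$ of its elements without repetitions, of finite length or of length $\omega$. We put $F(\alpha,n)=\{\beta(\alpha,l):l<n\}$, and denote by $\cC_\alpha$ the chain of all these finite sets. It contains $\varnothing$, and it contains $\alpha$ if $\alpha$ is finite.

\begin{proposition}\label{coherent}
The ordinals $\alpha<\omega_1$ can be enumerated so that
\begin{equation}\label{coh}
\gamma\in F\in\cC_\alpha\quad\Longrightarrow\quad F\cap\gamma\in\cC_\gamma.
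\end{equation}
In particular, the family $\bigcup_{\alpha<\omega_1}\cC_\alpha$ is triangular.
\end{proposition}

\begin{proof}
Suppose that all ordinals below $\alpha$ have been enumerated in accordance with \eqref{coh}. Call a finite set $F\subset\alpha$ {\it closed} if $F\cap\gamma\in\cC_\gamma$ for every $\gamma\in F$. Initial segments of closed sets are closed. By \eqref{coh}, so is $F\cup\{\gamma\}$ for $F\in\cC_\gamma$ and $\gamma<\alpha$. Hence every finite subset of $\alpha$ lies in a closed set.

Let $F\subsetneq G$ be closed. We claim that some element of $G\setminus F$ can be added to $F$ so that the result is closed. If $F$ is an initial segment of $G$, add $\min(G\setminus F)$. Otherwise, let $\gamma=\max F$. Then $F\cap\gamma\subsetneq G\cap\gamma$, and both sets belong to $\cC_\gamma$. If $F'$ is the successor of $F\cap\gamma$ in $\cC_\gamma$, then $F'\cup\{\gamma\}$ is the required closed set.

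Since $\alpha$ is countable, it is the union of an increasing sequence of closed sets beginning with $\varnothing$. By the claim, we can refine this sequence so that one element is added at each step. This gives an enumeration of $\alpha$ satisfying \eqref{coh}. The last assertion holds because each $\cC_\gamma$ is a chain.
\end{proof}

Fix such enumerations, and let $\Omega=\{-1,1\}^{\omega_1}$. Let $\cH_\alpha$ be the Haar system of the sequence $\beta(\alpha,0),\beta(\alpha,1),\dots$, and define
$$\cH=\{1\}\cup\{r_\alpha h:\ \alpha<\omega_1,\ h\in\cH_\alpha\}.$$
Thus $\cH$ consists of $1$, the Rademacher functions, and the functions
\begin{equation}\label{elements}
r_\alpha\, r_{\beta(\alpha,n)}\,\chi_\Delta,\qquad\Delta\text{ an atom of }\Sigma_{F(\alpha,n)}.
\end{equation}
The system $\cH$ is orthogonal, since each $\cH_\alpha$ is orthogonal and depends only on coordinates below $\alpha$. Its linear span is the space of all Walsh polynomials. Indeed, if $A$ is finite and $\alpha=\max A$, then $A\setminus\{\alpha\}\subset F(\alpha,n)$ for some $n$, and so $\prod_{\gamma\in A}r_\gamma$ lies in the span of $r_\alpha\cH_\alpha$.

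\section{A maximal inequality for triangular families}\label{maxsec}

Different ordinals give rise to different filtrations, which must be controlled simultaneously. The following two propositions do this. Throughout the section, $V=\{1,\dots,d\}$; no constant depends on $d$.

\begin{proposition}\label{cover}
Let $F_1,\dots,F_N\subset V$ satisfy \eqref{tri}, and let $B_j\in\Sigma_{F_j}$. There are $\Sigma_{F_j}$-measurable functions $u_j$ with $0\le u_j\le\chi_{B_j}$ whose sum $Z=\sum_ju_j$ satisfies
$$\bP\Big(\bigcup_{j=1}^NB_j\Big)\le2\,\bE Z\qquad\text{and}\qquad\bE Z^2\le100\,\bE Z.$$
\end{proposition}

By itself, Proposition \ref{cover} gives a maximal inequality of weak type $(2,2)$. A second use of \eqref{tri} extends it to every exponent above $1$.

\begin{proposition}\label{maximal}
For each $1<s<\infty$, there is a constant $K_s\ge1$ such that
$$\Big\|\max_{F\in\cF}\bE_F|f|\Big\|_s\le K_s\|f\|_s$$
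for every nonempty triangular family $\cF$ of subsets of $V$ and every function $f$ on $\{-1,1\}^V$.
\end{proposition}

\subsection{Selection of the events}\label{select}
Let $F_j$ and $B_j$ be as in Proposition \ref{cover}. For $0\le v\le d$, put $P_v=\bE_{\{1,\dots,v\}}$; in particular, $P_0=\bE$. For $i<j$, let $m_{ij}=\max(F_i\cap F_j)$, with $m_{ij}=0$ if the intersection is empty. By \eqref{tri},
\begin{equation}\label{meet}
F_i\cap F_j=F_i^{m_{ij}},\qquad\text{and so}\qquad F_i^v\subset F_j\ \text{ for }v\le m_{ij}.
\end{equation}

We shall choose events $A_j\subset B_j$ in $\Sigma_{F_j}$. In terms of them, define
$$D_j=\prod_{i<j}\Big(1-\frac12\chi_{A_i}\Big),\qquad
g_j=D_j-D_{j+1}=\frac12\chi_{A_j}D_j,\qquad u_j=\bE_{F_j}g_j,$$
and, for $0\le v\le d$,
$$u_j^v=P_vu_j=\bE_{F_j^v}g_j,\qquad s_j^v=\bE_{F_j^v}D_j,\qquad\pi_j^v=\frac{u_j^v}{s_j^v}.$$
The last three functions are $\Sigma_{F_j^v}$-measurable and are determined by $A_1,\dots,A_j$. Moreover, $s_j^v>0$, $0\le\pi_j^v\le1/2$ and $0\le u_j\le\chi_{A_j}$.

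The events are chosen recursively:
\begin{equation}\label{Aj}
A_j=B_j\cap\bigcap_{v=1}^d\Big\{\sum_{i<j:\ m_{ij}\ge v}\pi_i^v\le1\Big\}.
\end{equation}
By \eqref{meet}, we do have $A_j\in\Sigma_{F_j}$.

Apply Lemma \ref{markov} with $\phi_l=1-\frac12\chi_{A_l}$. It says that $\bE_GD_{i+1}=(1-\pi_i^v)\,\bE_GD_i$, provided that $G$ meets each of $F_1,\dots,F_i$ in an initial segment and $G\cap F_i=F_i^v$. Taking first $G=\{1,\dots,v\}$ and then $G=F_j^v$, we obtain
\begin{equation}\label{products}
P_vD_j=\prod_{i<j}(1-\pi_i^v),\qquad\quad s_j^v=\prod_{i<j}\big(1-\pi_i^{\min(v,m_{ij})}\big).
\end{equation}

Put $g=\sum_jg_j=1-D_{N+1}$ and $a=\bE g=\bE Z\le1$. On $A_j$, we have $P_dg=g\ge1/2$. At a point of $B_j\setminus A_j$, there is a $v$ with $\sum_{i<j}\pi_i^v>1$, and then \eqref{products} yields $P_vD_{N+1}\le P_vD_j\le e^{-1}$. Hence $\max_vP_vg\ge1/2$ on $\bigcup_jB_j$. By Doob's inequality,
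\begin{equation}\label{union}
\bP\Big(\bigcup_jB_j\Big)\le2a.
\end{equation}

\subsection{Proof of Proposition \ref{cover}}

\begin{proof}[Proof of Proposition \ref{cover}]
We take the functions $u_j$ just constructed. In view of \eqref{union}, only $\bE Z^2$ remains to be estimated. Define
$$\rho_j^v=\prod_{i<j:\ m_{ij}\le v}\big(1-\pi_i^{m_{ij}}\big),\qquad0\le v\le d.$$
This function is $\Sigma_{F_j^v}$-measurable by \eqref{meet}, and it is non-increasing in $v$. By \eqref{products}, $2^{-N}<s_j^v\le\rho_j^v\le1$. For $k\ge0$, let $\tau_{j,k}$ be the least $v$ with $\rho_j^v\le2^{-k}$, and let $\tau_{j,k}=d$ if there is none. These are stopping times for the filtration $(\Sigma_{F_j^v})_v$, hence also for $(\Sigma_{\{1,\dots,v\}})_v$. We have $0=\tau_{j,0}\le\tau_{j,1}\le\dots\le\tau_{j,N}=d$, and
\begin{equation}\label{small}
s_j^v\le2^{-k}\quad\text{and}\quad u_j^v\le2^{-k}\pi_j^v\qquad\text{on }\{\tau_{j,k}<v\}.
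\end{equation}

Cut $u_j$ into strips by setting
$$z_{j,k}=u_j^{\tau_{j,k+1}}-u_j^{\tau_{j,k}}
=\sum_{v=1}^d\chi_{\{\tau_{j,k}<v\le\tau_{j,k+1}\}}(P_v-P_{v-1})u_j,$$
and let $Z_k=\sum_jz_{j,k}$. Then $Z=a+\sum_{k=0}^{N-1}Z_k$ and $\bE Z_k=0$. We claim that
\begin{equation}\label{claim}
\bE Z_k^2\le7\cdot2^{-k}a.
\end{equation}
This suffices, because it gives
$$\bE Z^2\le a^2+7a\Big(\sum_{k\ge0}2^{-k/2}\Big)^2\le100a.$$

Fix $k$. By the orthogonality of martingale differences, \eqref{small} and optional stopping,
$$\bE z_{j,k}^2\le\bE\Big[\chi_{\{\tau_{j,k}<\tau_{j,k+1}\}}\big(u_j^{\tau_{j,k+1}}\big)^2\Big]
\le2^{-k}\,\bE u_j^{\tau_{j,k+1}}=2^{-k}\,\bE u_j.$$
Thus the diagonal terms contribute at most $2^{-k}a$ to $\bE Z_k^2$.

Now let $i<j$, and consider the stopping times
$$\sigma=\max(\tau_{i,k},\tau_{j,k}),\qquad\tau=\min(\tau_{i,k+1},\tau_{j,k+1},m_{ij}),$$
which depend on the pair $(i,j)$. The product $(u_i^v-u_i^{v-1})(u_j^v-u_j^{v-1})$ vanishes unless $v\in F_i\cap F_j$, and the event $\{\sigma<v\le\tau\}$ belongs to $\Sigma_{\{1,\dots,v-1\}}$. Therefore,
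\begin{align}
\bE z_{i,k}z_{j,k}
&=\sum_{v=1}^d\bE\big[\chi_{\{\sigma<v\le\tau\}}(u_i^v-u_i^{v-1})(u_j^v-u_j^{v-1})\big]\nonumber\\
&=\bE\big[\chi_{\{\sigma<\tau\}}(u_i^\tau u_j^\tau-u_i^\sigma u_j^\sigma)\big]
\le\bE\big[\chi_{\{\sigma<\tau\}}u_i^\tau u_j\big].\label{pair}
\end{align}
In the last step we dropped a nonpositive term and used optional stopping. The event $\{\sigma<\tau\}$ is covered by the three cases below. In each case, we sum the corresponding part of the right-hand side of \eqref{pair} over all pairs $i<j$.

\smallskip
(a) $\sigma<\tau=\tau_{j,k+1}$. Fix $j$ and a point of $A_j$; recall that $u_j$ vanishes off $A_j$. The value $v=\tau_{j,k+1}$ does not depend on $i$, and every index $i$ falling under this case satisfies $\tau_{i,k}<v\le m_{ij}$. By \eqref{small} and \eqref{Aj}, the sum of $u_i^\tau$ over these indices is at most
$$2^{-k}\sum_{i<j:\ m_{ij}\ge v}\pi_i^v\le2^{-k}.$$
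So this case contributes at most $2^{-k}\sum_j\bE u_j=2^{-k}a$.

\smallskip
(b) $\sigma<\tau=m_{ij}<\tau_{j,k+1}$. Fix $j$ and a point at which some index $i$ falls under this case. Put $v'=\tau_{j,k}$ and $v''=\tau_{j,k+1}-1$. Each such index satisfies $v'<m_{ij}\le v''$ and, by \eqref{small}, $u_i^\tau\le2^{-k}\pi_i^{m_{ij}}$. The definition of the cuts gives $\rho_j^{v'}\le2^{-k}$ and $\rho_j^{v''}>2^{-k-1}$. Hence,
$$\sum_{i<j:\ v'<m_{ij}\le v''}\pi_i^{m_{ij}}\le\log\frac{\rho_j^{v'}}{\rho_j^{v''}}<\log2.$$
So this case also contributes at most $2^{-k}a$.

\smallskip
(c) $\sigma<\tau=\tau_{i,k+1}$. This time we fix $i$ and sum over $j$. The function
$$\xi_v=\chi_{\{\tau_{i,k}<\tau_{i,k+1}=v\}}\,u_i^v$$
is nonnegative and $\Sigma_{F_i^v}$-measurable. If $j>i$ and $m_{ij}\ge v$, then $\xi_v$ is $\Sigma_{F_j}$-measurable by \eqref{meet}, so that $\bE(\xi_vu_j)=\bE(\xi_vg_j)$. Since $\sum_{j>i}g_j\le D_i$, the terms with this $i$ add up to at most
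\begin{align*}
\sum_{v=1}^d\ \sum_{j>i:\ m_{ij}\ge v}\bE(\xi_vg_j)
&\le\sum_{v=1}^d\bE(\xi_vD_i)=\sum_{v=1}^d\bE(\xi_vs_i^v)\\
&\stackrel{\eqref{small}}{\le}2^{-k}\,\bE u_i^{\tau_{i,k+1}}=2^{-k}\,\bE u_i.
\end{align*}
Summing over $i$, we get $2^{-k}a$ once more.

\smallskip
Thus $\sum_{i<j}\bE z_{i,k}z_{j,k}\le3\cdot2^{-k}a$. Together with the estimate for the diagonal terms, this proves \eqref{claim}.
\end{proof}

\subsection{Proof of Proposition \ref{maximal}}

\begin{proof}[Proof of Proposition \ref{maximal}]
List $\cF$ as in Lemma \ref{order}, and put $Mf=\max_j\bE_{F_j}|f|$. Given $\lambda>0$, apply Proposition \ref{cover} to the events $B_j=\{\bE_{F_j}|f|>\lambda\}$. Let $a=\bE Z$, and define
$$H_j=\sum_{i<j}\bE_{F_j}u_i,\qquad y_j=u_j\chi_{\{H_j\le100\}},\qquad Y=\sum_jy_j.$$
Each $y_j$ is $\Sigma_{F_j}$-measurable. Since $\sum_j\bE(u_jH_j)=\sum_{i<j}\bE(u_iu_j)\le50a$, Markov's inequality gives
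\begin{equation}\label{mass}
a/2\le\bE Y\le a.
\end{equation}

Next, we bound the moments of $Y$. We have $\bE Y^n\le n!\,J_n$, where
$$J_n=\sum_{j_1\le\dots\le j_n}\bE(y_{j_1}\cdots y_{j_n}).$$
Let $n\ge2$, fix $j_2\le\dots\le j_n$, and put $G=F_{j_2}\cup\dots\cup F_{j_n}$. For $i<j_2$, the sets $F_i\cap F_{j_t}$, $2\le t\le n$, are initial segments of $F_i$. One of them therefore equals $F_i\cap G$, and so
$$\bE_Gy_i\le\bE_Gu_i\le\sum_{t=2}^n\bE_{F_{j_t}}u_i.$$
Consequently, wherever the $\Sigma_G$-measurable product $y_{j_2}\cdots y_{j_n}$ is nonzero,
$$\sum_{i\le j_2}\bE_Gy_i\le1+\sum_{t=2}^nH_{j_t}\le100n.$$
It follows that $J_n\le100nJ_{n-1}$. Thus $\bE Y^n\le C_na$, with $C_n=100^n(n!)^2$.

Let $n'=n/(n-1)$. As $y_j$ is $\Sigma_{F_j}$-measurable and vanishes off $B_j$,
$$\frac{\lambda a}2\stackrel{\eqref{mass}}{\le}\lambda\sum_j\bE y_j\le\sum_j\bE\big(y_j\,\bE_{F_j}|f|\big)
=\bE(Y|f|)\le(C_na)^{1/n}\|f\|_{n'}.$$
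Hence,
$$\bP(Mf>\lambda)\le2a\le2\big(2C_n^{1/n}\big)^{n'}\lambda^{-n'}\|f\|_{n'}^{n'}.$$
The sublinear operator $M$ also satisfies $\|Mf\|_\infty\le\|f\|_\infty$. It remains to choose $n$ with $n'<s$ and to apply the Marcinkiewicz interpolation theorem.
\end{proof}

\section{Applications}\label{appl}

We return to the system $\cH$ on $\Omega=\{-1,1\}^{\omega_1}$ defined in Section \ref{constr}.

\begin{theorem}\label{main}
For every $1<p<\infty$, the system $\cH$ is an unconditional basis of $L_p(\{-1,1\}^{\omega_1})$.
\end{theorem}

\begin{proof}
The span of $\cH$ is the space of Walsh polynomials, which is dense in $L_p(\Omega)$. Let $T$ be the operator on this span which multiplies each element of $\cH$ by a prescribed sign. We must bound its norm independently of the signs. Since $\cH$ is orthogonal, $T$ is symmetric and isometric with respect to the inner product of $L_2$. By duality, we may therefore assume that $p>2$.

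A Walsh polynomial $f$ and its image can be written as
$$f=b+\sum_{\alpha\in I}r_\alpha f_\alpha,\qquad Tf=\pm b+\sum_{\alpha\in I}r_\alpha T_\alpha f_\alpha.$$
Here $b$ is a constant, $I$ is finite and may be assumed nonempty, $f_\alpha$ is $\Sigma_{F(\alpha,n_\alpha)}$-measurable for some $n_\alpha$, and $T_\alpha$ changes signs in the Haar system $\cH_\alpha$. In the increasing order of $\alpha$, both expressions are sums of martingale differences. By \eqref{burk}, it suffices to prove that
\begin{equation}\label{vector}
\Big\|\sum_{\alpha\in I}(T_\alpha f_\alpha)^2\Big\|_{p/2}\le C\,\Big\|\sum_{\alpha\in I}f_\alpha^2\Big\|_{p/2},
\end{equation}
with $C$ depending only on $p$.

The finite family $\cF=\{F(\alpha,n):\alpha\in I,\ n\le n_\alpha\}$ is triangular by Proposition \ref{coherent}. We work on the finite cube $\{-1,1\}^V$, where $V=\bigcup\cF$. Let $s$ be the exponent conjugate to $p/2$. By Proposition \ref{maximal}, the operator $Mh=\max_{F\in\cF}\bE_F|h|$ has norm at most $K=K_s$ in $L_s$. Given $\varphi>0$ with $\|\varphi\|_s=1$, we follow Rubio de Francia \cite{RdF} and set
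$$w=\sum_{t=0}^\infty(2K)^{-t}M^t\varphi.$$
Then $\varphi\le w$, $\|w\|_s\le2$ and $Mw\le2Kw$.

Fix $\alpha\in I$ and put $w_\alpha=\bE_{F(\alpha,n_\alpha)}w$. For $n\le n_\alpha$, we apply $\bE_{F(\alpha,n_\alpha)}$ to the inequality $\bE_{F(\alpha,n)}w\le2Kw$ and get $\bE_{F(\alpha,n)}w_\alpha\le2Kw_\alpha$. Hence,
$$\bE_{F(\alpha,n)}w_\alpha\cdot\bE_{F(\alpha,n)}(w_\alpha^{-1})\le2K.$$
Both $f_\alpha$ and $T_\alpha f_\alpha$ are $\Sigma_{F(\alpha,n_\alpha)}$-measurable, so Lemma \ref{weight} gives
$$\bE\big((T_\alpha f_\alpha)^2\varphi\big)\le\bE\big((T_\alpha f_\alpha)^2w_\alpha\big)
\le(2cK)^2\,\bE(f_\alpha^2w_\alpha)=(2cK)^2\,\bE(f_\alpha^2w).$$
We sum over $\alpha$, apply H\"older's inequality and take the supremum over $\varphi$. This yields \eqref{vector} with $C=2(2cK)^2$.
\end{proof}

\begin{cor}\label{symcor}
For a separable symmetric function space $E$ on $(0,1)$, the following are equivalent:

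{\rm(i)} $1<p_E\le q_E<\infty$;

{\rm(ii)} $\cH$ is an unconditional basis of $E(\Omega)$;

{\rm(iii)} $E(\Omega)$ embeds into a space with an unconditional basis.

\noindent In particular, all reflexive Orlicz spaces on $\Omega$ and all Lorentz spaces $L_{p,q}(\Omega)$, $1<p<\infty$, $1\le q<\infty$, have unconditional bases.
\end{cor}

\begin{proof}
Assume (i). Every measurable function on $\Omega$ depends, up to a null set, on countably many coordinates. Since $E$ is separable, Walsh polynomials are therefore dense in $E(\Omega)$. For $\omega\le\alpha<\omega_1$, the measure space $\{-1,1\}^\alpha$ is isomorphic to $(0,1)$, and the Walsh polynomials on it are invariant under every change of signs $T$ in $\cH$. By Theorem \ref{main} and interpolation, $T$ is bounded in $E(\{-1,1\}^\alpha)$, uniformly in $\alpha$ and in the signs. This proves (ii), which obviously implies (iii).

If (iii) holds, then $E$, being a separable subspace of $E(\Omega)$, embeds into the closed span of countably many elements of an unconditional basis. This implies (i); see Subsection \ref{symm}.
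\end{proof}

The basis also yields a counterpart of the decomposition of triangular matrices into Hilbertian strips used in \cite{AL,AHS}.

\begin{cor}
For $1<p<\infty$, the space $L_p(\Omega)$ is the unconditional sum of a sequence of subspaces, each isomorphic to a Hilbert space.
\end{cor}

\begin{proof}
Let $X_{-1}$ be the closed span of $1$ and the Rademacher functions. For $n\ge0$, let $X_n$ be the closed span of the functions \eqref{elements} with this value of $n$. By Theorem \ref{main}, these subspaces form an unconditional decomposition. The space $X_n$ is spanned by Walsh polynomials of degree at most $n+2$. On such polynomials, the norms of $L_p$ and $L_2$ are equivalent, with constants depending only on $p$ and $n$ \cite{Bon}.
\end{proof}

\begin{rem}
The space $L_p(0,1;\ell_2(\Gamma))$ has an obvious unconditional basis, and it is isomorphic to $L_p(0,1)$ for countable $\Gamma$. However, for $p>2$ it does not contain $L_p(\Omega)$, whatever $\Gamma$ is. This can be seen by the test on small atoms from \cite[Lemma~2.1]{AHS}.

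Suppose that $J:L_p(\Omega)\to L_p(0,1;\ell_2(\Gamma))$ is bounded and $\|Jx\|\ge\|x\|$. Fix $n=2^k$. Take uncountably many functions of the form $x=r_\gamma\chi_\Delta$, with $\bP(\Delta)=1/n$, depending on disjoint sets of coordinates. Every signed sum of $n$ of them has norm at most a constant $C(p)$, because $\bE\exp(\sum\chi_\Delta)\le e^{e-1}$. Since $L_p(0,1)$ is separable, we can choose $n$ of them for which the functions $\|Jx(\cdot)\|_{\ell_2(\Gamma)}$ are arbitrarily close to each other. Averaging over signs and using the parallelogram identity, we get $n^{1/2-1/p}\le C(p)\|J\|$. This fails for large $n$.
\end{rem}

\section{Arbitrary measures and larger densities}

By Maharam's theorem, every space $L_p(\mu)$, $1\le p<\infty$, is isometric to an $\ell_p$-sum of spaces $L_p(\{-1,1\}^\kappa)$, where each $\kappa$ is $0$ or an infinite cardinal (see \cite[Chapter 5]{Lac}). For infinite $\kappa$, such a summand has density $\kappa$. We can now put Theorem \ref{main} next to the result of Enflo and Rosenthal.

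\begin{theorem}
Let $1<p<\infty$, $p\ne2$.
\begin{enumerate}
\item For every measure $\mu$ with $\operatorname{dens}L_p(\mu)\le\aleph_1$, the space $L_p(\mu)$ has an unconditional basis, with a constant depending only on $p$.
\item If ZFC is consistent, then the statement that $L_p(\{-1,1\}^{\mathfrak c})$ has an unconditional basis, where $\mathfrak c=2^{\aleph_0}$, can be neither proved nor refuted in ZFC.
\end{enumerate}
\end{theorem}

\begin{proof}
(1) All the summands have $\kappa\le\omega_1$. By Theorem \ref{main}, the system $\{1\}\cup\bigcup_{\alpha<\kappa}r_\alpha\cH_\alpha$ is an unconditional basis of $L_p(\{-1,1\}^\kappa)$, with a constant independent of $\kappa$. The union of these bases is an unconditional basis of the $\ell_p$-sum.

(2) If $\mathfrak c=\aleph_1$, a basis exists by (1). If $\mathfrak c>\aleph_\omega$, there is none by \cite{ER}. Each of these hypotheses is consistent with ZFC (see \cite{Jech}).
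\end{proof}

Triangular families cannot take us beyond $\aleph_1$. Suppose that every finite subset of a linearly ordered set $V$ lies in a member of a triangular family. Then each set $\{x\in V:x\le v\}$ is the union of a chain of finite sets, and hence is countable. This forces $|V|\le\aleph_1$.

\begin{quest}
Let $1<p<\infty$, $p\ne2$, and $2\le n<\omega$. Does $L_p(\{-1,1\}^{\omega_n})$ have an unconditional basis, and is the answer decided by ZFC?
\end{quest}

\end{document}
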